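\documentclass[11pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\trem}{trem}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diag}{diag}

\title{Hausdorff dimension of horocycle orbit closures via cyclic splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Chaika, Smillie and Weiss found a horocycle orbit closure in $\mathcal H(1,1)$ whose Hausdorff dimension lies in $[11/2,6)$. We prove that its dimension is exactly $11/2$. More generally, for all $g\ge2$ and all integers $1\le k\le g/2$, we obtain horocycle orbit closures of dimension exactly $9/2+k$ in $\mathcal H(g-1,g-1)$. They are closures of families of surfaces that split cyclically into $g$ sheared copies of one slit torus. Dehn twists of the splitting give the lower bound. For the upper bound we count sequences of twists and use the intersection form to control the deformations compatible with each sequence.
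\end{abstract}

\section{Introduction}\label{sec:intro}
A translation surface is a compact Riemann surface together with a nonzero holomorphic one-form $\omega=dx+i\,dy$. The surfaces of a given area whose forms have zeros of orders $k_1,\ldots,k_m$ make up a stratum $\mathcal H(k_1,\ldots,k_m)$. The group $\SL_2(\R)$ acts on each stratum through the flat charts, and the \emph{horocycle flow} is the action of
\[
U=\{u_r:r\in\R\},\qquad u_r=\begin{pmatrix}1&r\\0&1\end{pmatrix}.
\]
We work in $\mathcal H(g-1,g-1)$ with $g\ge2$ and normalize the area to be $g$. Rescaling gives the same statements at area one. Hausdorff dimension is measured in period coordinates.

Put $G=\Z/g\Z$. Given a unimodular lattice $\Lambda$ and $z\in\R^2\setminus\Lambda$, cut $g$ copies of $\R^2/\Lambda$ along the segment $[0,z]$ and glue them in cyclic order. The resulting surface $M(\Lambda,z)$ is a cyclic cover of the torus branched over two points. Let $\sigma$ be the deck transformation taking each copy to the next. These surfaces form a closed five-dimensional locus $\mathcal E_g\subset\mathcal H(g-1,g-1)$.

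Call a function on a translation surface $M$ \emph{invariant} if it is bounded, measurable, and preserved by the horizontal flow up to null sets. If $\phi$ is real and invariant, then $\phi\,dy$ is closed. Replacing $dx$ by $dx+\phi\,dy$ gives another surface in the same stratum, the \emph{tremor} $\trem(M,\phi)$ of \cite{CSW}.

Suppose that $M\in\mathcal E_g$ has no horizontal saddle connection. The flow on the base torus is then ergodic, so the number of ergodic components of area on $M$ divides $g$. It equals $g$ exactly when $M$ has a \emph{sheet function}, by which we mean an invariant function
\[
j:M\longrightarrow G,\qquad j\circ\sigma=j+1.
\]
In that case the real invariant functions are the compositions $s\circ j$ with $s:G\to\R$. For prime $g$, a sheet function exists whenever the flow is not ergodic. Expand $s=\sum_\chi\hat s(\chi)\chi$ in the characters of $G$, and let $k(s)$ be the number of conjugate pairs $\{\chi,\bar\chi\}$ of nontrivial characters with $\hat s(\chi)\ne0$. A real character counts as one pair.

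\begin{theorem}\label{thm:main}
Let $g\ge2$, and let $M\in\mathcal E_g$ have a sheet function $j$ and no horizontal saddle connection. For every nonconstant $s:G\to\R$,
\begin{equation}\label{eq:main}
\dim_H\overline{U\trem(M,s\circ j)}=\frac92+k(s).
\end{equation}
Such surfaces $M$ exist. In particular, $\mathcal H(g-1,g-1)$ contains horocycle orbit closures of dimension $9/2+k$ for every integer $1\le k\le g/2$.
\end{theorem}

Eskin--Mirzakhani--Mohammadi \cite{EMM} proved that orbit closures of $\SL_2(\R)$, and of its upper triangular subgroup, are affine invariant submanifolds. For $U$ alone, minimal sets were classified by Smillie--Weiss \cite{SW}. Analogues of Ratner's theorems hold in loci of branched covers of lattice surfaces, by Eskin--Marklof--Morris \cite{EMaMo}, and in the eigenform loci of $\mathcal H(1,1)$, by Bainbridge--Smillie--Weiss \cite{BSW}.

Chaika--Smillie--Weiss \cite{CSW} showed that no such description holds in a whole stratum. Fix $a>0$, and consider the tremors $\trem(M,\phi)$ in which $M\in\mathcal E_2$ has no horizontal cylinder, $\phi\circ\sigma=-\phi$, and $|\phi|\le a$. They proved that the closure of this set contains a dense horocycle orbit and that
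\[
\frac{11}2\le\dim_H\overline{\{\trem(M,\phi)\}}<6;
\]
see \cite[Theorems 1.8 and 1.9]{CSW}. To our knowledge, the exact dimension had not been determined. Theorem~\ref{thm:main} shows that it is $11/2$. The dense orbit in \cite{CSW} is found by a category argument. We show that every tremor with $|\phi|=a$ and no horizontal saddle connection has a dense orbit; see Corollary~\ref{cor:genus-two}. Our argument says nothing about $\mathcal H(2)$.

The higher-genus setting is suggested by the work of Wei \cite{Wei} on nonergodic directions in $\mathcal H(g-1,g-1)$. From that paper we take the following scheme: split the surface cyclically into $g$ slit tori, as in Eskin--Masur--Zorich \cite{EMZ}, and change the splitting by Dehn twists. Both papers also study horocycle orbits on the tori and weigh the number of integer histories of twists against the size of the set of periods compatible with each history. In \cite{Wei} the last step bounds a loss of mass. Here it gives a covering of the orbit closure. Our tori are sheared copies of one another, so Hedlund's theorem takes the place of effective equidistribution.

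Several other ideas have earlier sources. Nonergodic slit constructions with summable area exchange go back to Veech \cite{Veech} and Masur--Smillie \cite{MS}, and their dimension was studied by Cheung \cite{Cheung} and Cheung--Hubert--Masur \cite{CHM}. Their description by continued fractions appears in \cite{Veech,GP}. Approximating a tremor by surfaces with a horizontal slit, and lowering its size by exchanging area between the tori, are ideas of \cite{CSW}.

There are two difficulties. First, the surfaces with a sheet function form a set of dimension $9/2$, but the class $[\phi\,dy]$ depends irregularly on the surface. The dimension of the set of tremors therefore cannot be read off from that of its base. In \S\ref{sec:fibers} we show that classes arising from a common history have very small intersection number, which confines them to a thin rectangle. Second, for $g>2$ one must decide which deformations occur in the closure. A reflection symmetry allows only one real parameter for each pair $\{\chi,\bar\chi\}$, and a small twist changes all these parameters by the same factor. In \S\ref{sec:twists} we find larger twists that separate them.

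The orbit closures have an explicit description. For $\rho\in\R$ with $(\rho,0)\notin\Lambda$, let $S(\Lambda,\rho,s)$ be the surface obtained by gluing the tori
\[
\R^2/u_{s(i)}\Lambda,\qquad i\in G,
\]
in cyclic order along the horizontal slit $(\rho,0)$. Let $Z(s)$ be the closure of the set of all these surfaces, as $\Lambda$ and $\rho$ vary.

\begin{theorem}\label{thm:closure}
If $M\in\mathcal E_g$ has a sheet function $j$ and no horizontal saddle connection, then for every $s:G\to\R$,
\[
\overline{U\trem(M,s\circ j)}=Z(s).
\]
In particular, the orbit closure does not depend on $M$.
\end{theorem}

\section{Cyclic splittings and tremors}\label{sec:cyclic}
We write $v=(v_x,v_y)$, $v\times w=\det(v,w)$ and $D_q=\diag(1/q,q)$. The set of zeros of a surface is $\Sigma$. A lattice is \emph{aperiodic} if it has no nonzero horizontal vector. We use three classical results.

\begin{theorem}[Period coordinates, {\cite[\S1.1]{KZ}}]\label{thm:periods}
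On the space of marked surfaces of arbitrary area with given zero orders, the map $(X,\omega)\mapsto[\omega]\in H^1(X,\Sigma;\C)$ is a local diffeomorphism.
\end{theorem}

Countably many charts suffice, so a set of marked surfaces has the same Hausdorff dimension as its set of periods and as its image in the stratum.

\begin{theorem}[Hedlund, \cite{Hedlund}]\label{thm:hedlund}
The $U$-orbit of an aperiodic unimodular lattice is dense in the space of unimodular lattices.
\end{theorem}

\begin{theorem}[Eilenberg's inequality, {\cite[2.10.25]{Federer}}]\label{thm:slices}
Let $E\subset\R^n$ and let $F:\R^n\to\R^m$ be linear. If $\dim_H(E\cap F^{-1}y)\ge b$ for every $y\in F(E)$, then $\dim_HE\ge\dim_HF(E)+b$.
\end{theorem}

The monodromy of $M(\Lambda,z)$ along a loop in the base torus is its intersection number with $[0,z]$, taken modulo $g$. Crossings are counted with multiplicity if the segment overlaps itself. Replacing $z$ by any $w\in z+g\Lambda$ leaves the monodromy unchanged. We call each such $w$ a \emph{slit} of $M=M(\Lambda,z)$. It determines a sheet index
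\[
j_w:M\longrightarrow G,\qquad j_w\circ\sigma=j_w+1,
\]
which is unique up to an additive constant and is locally constant off the preimage of $[0,w]$. In the coordinates $(x,j_w)$, the map $(x,i)\mapsto(w-x,-i)$ is an involution of $M$ with derivative $-I$. We call the $g$ lifts of $x\mapsto z-x$ the \emph{reflections} of $M$. Each reflection $\iota$ is an involution with $\iota\sigma=\sigma^{-1}\iota$.

We need a few properties of tremors from \cite{CSW}, which are elementary for bounded $\phi$. In a flow box, $\phi$ is a function of $y$, and the tremor has the chart $(x+\int\phi\,dy,\ y)$. The identity map $M\to\trem(M,\phi)$ is therefore $(1+\|\phi\|_\infty)$-bi-Lipschitz, and
\begin{equation}\label{eq:commute}
u_r\trem(M,\phi)=\trem(u_rM,\phi)=\trem(M,\phi+r).
\end{equation}
The surfaces $\trem(M,t\phi)$ form a continuous path of marked surfaces with periods
\begin{equation}\label{eq:path}
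[\omega]+t\,[\phi\,dy].
\end{equation}
By uniqueness of lifts under the period map, the tremor depends only on $M$ and $[\phi\,dy]$.

\begin{lemma}\label{lem:limits}
Let $\phi_n$ be uniformly bounded real invariant functions on $M_n=M(\Lambda_n,z_n)$.
\begin{enumerate}
\item Suppose that $(\Lambda_n,z_n)\to(\Lambda,z)$ with $z\notin\Lambda$. A subsequence of $\phi_n$ converges weak-$*$, in flat charts, to an invariant function $\phi$ on $M=M(\Lambda,z)$. Along any such subsequence, $\trem(M_n,\phi_n)\to\trem(M,\phi)$.
\item If $\trem(M_n,\phi_n)$ converges, then a subsequence satisfies the hypothesis of \textup{(1)}, after each $z_n$ is changed by an element of $g\Lambda_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a small rectangle in $M\setminus\Sigma$, the $\phi_n$ are bounded functions of $y$ alone. Weak-$*$ compactness gives a limit of the same kind. The integrals of $\phi_n\,dy$ along a segment in such a rectangle converge, and a segment of length $\delta$ near $\Sigma$ contributes $O(\delta)$. Hence $[\phi_n\,dy]\to[\phi\,dy]$. The path \eqref{eq:path} for $0\le t\le1$ is compact. By Theorem~\ref{thm:periods}, nearby segments of periods lift to nearby paths, and these lifts are the tremor paths of $M_n$. This proves (1).

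In (2), the bi-Lipschitz bound keeps the saddle connections of $M_n$ from becoming short. Thus neither $\Lambda_n\setminus\{0\}$ nor $z_n+\Lambda_n$ contains a short vector, and Mahler's criterion applies.
\end{proof}

For a horizontal slit $w=(\rho,0)$, the index $j_w$ is a sheet function, and
\[
S(\Lambda,\rho,s)=\trem(M(\Lambda,w),s\circ j_w),\qquad u_rS(\Lambda,\rho,s)=S(u_r\Lambda,\rho,s).
\]
By Lemma~\ref{lem:limits}, this surface depends continuously on $(\Lambda,\rho,s)$. The set $Z(s)$ is $U$-invariant and, by \eqref{eq:commute}, is unchanged when a constant is added to $s$. From now on we assume that $s$ has mean zero. Theorem~\ref{thm:hedlund} and continuity give the following criterion.

\begin{lemma}\label{lem:criterion}
Let $Z$ be closed and $U$-invariant. Suppose that, for every $\rho$ in a dense subset of $\R$, the set $Z$ contains $S(\Lambda,\rho,s)$ for some aperiodic $\Lambda$. Then $Z\supset Z(s)$.
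\end{lemma}

\begin{lemma}\label{lem:structure}
Every point of $Z(s)$ has the form $\trem\bigl(M,\sum_{\chi\ne1}\hat s(\chi)\psi_\chi\bigr)$ with $M\in\mathcal E_g$, where the $\psi_\chi$ are invariant and, for some reflection $\iota$,
\begin{equation}\label{eq:psi}
|\psi_\chi|\le1,\qquad \psi_\chi\circ\sigma=\chi(1)\psi_\chi,\qquad
\psi_\chi\circ\iota=\overline{\psi_\chi}=\psi_{\bar\chi}.
\end{equation}
\end{lemma}

\begin{proof}
For $S(\Lambda,\rho,s)$, take $\psi_\chi=\chi(j_w)$ and the reflection with $j_w\circ\iota=-j_w$. Given a convergent sequence of such surfaces, apply Lemma~\ref{lem:limits}. Each surface has only $g$ reflections, so we may assume that the reflections converge. The conditions \eqref{eq:psi} pass to weak-$*$ limits.
\end{proof}

Finally, we fix coordinates. Let $P<\SL_2(\R)$ be the group of upper triangular matrices with positive diagonal, and put $\Lambda_\alpha=\Z(1,\alpha)+\Z(0,1)$. Every surface of $\mathcal E_g$ over an aperiodic lattice can be written as
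\begin{equation}\label{eq:chart}
p\,M(\Lambda_\alpha,(\gamma,\beta)),\qquad p\in P,\quad 0<\alpha<1,\quad\beta\in\R,\quad\gamma\in\R\setminus\Z.
\end{equation}
To see this, choose an oriented basis $(e_1,e_2)$ of $\Lambda$ with $(e_2)_y>0$ in which the first coordinate of $z$ is not an integer. Take $p(0,1)=e_2$, and add a multiple of $e_2$ to $e_1$ to arrange that $0<\alpha<1$.

For each interval $m<\gamma<m+1$, the parameters in \eqref{eq:chart} form a contractible chart. We fix a marking over it, so that $\sigma$ and the reflections act on one fixed space $H^1(M,\Sigma;\C)$. The factor $p$ takes invariant functions to invariant functions and multiplies $[\phi\,dy]$ by a positive scalar.

For irrational $\alpha=[0;a_1,a_2,\ldots]$ with convergents $p_n/q_n$, put
\begin{equation}\label{eq:convergents}
v_n=(q_n,\theta_n),\qquad\theta_n=q_n\alpha-p_n,\qquad \frac1{2q_{n+1}}<|\theta_n|<\frac1{q_{n+1}}.
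\end{equation}
Then $(v_{n-1},v_n)$ is a basis of $\Lambda_\alpha$, and the entries of $D_{q_n}v_{n-1}$ and $D_{q_n}v_n$ have absolute value at most one. In particular, the lattices $D_{q_n}\Lambda_\alpha$ stay in a compact set.

\section{Dehn twists and area exchange}\label{sec:twists}
We first compare the sheet indices of two slits.

\begin{lemma}\label{lem:twist}
Let $w$ be a slit of $M(\Lambda,z)$, let $v\in\Lambda$ be primitive, and put $w'=w+gbv$ with $b\in\Z$. Let $\Delta$ be the triangle with vertices $0,w,w'$, and let $N_\Delta(x)=\#(\Delta\cap(x+\Lambda))$. For a suitable additive constant in $j_{w'}$,
\begin{equation}\label{eq:triangle}
j_{w'}-j_w\equiv\pm N_\Delta\pmod g
\end{equation}
almost everywhere. In particular, $\area\{j_{w'}\ne j_w\}\le g|w\times v|$.
\end{lemma}

\begin{proof}
Both sides of \eqref{eq:triangle} are functions on the base torus. With the sign given by the orientation of $\Delta$, they have the same jumps across $[0,w]$ and $[0,w']$. The third side of $\Delta$ covers a closed geodesic $g|b|$ times, so it produces no jump modulo $g$. The difference is therefore constant. The triangle lies in the strip between $\R v$ and $w+\R v$, whose image in the torus has area at most $|w\times v|$.
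\end{proof}

Now take $\Lambda=\Z^2$ and $w'=w+(g,0)$. With the normalization \eqref{eq:triangle}, define the \emph{multiplier} of this twist at a nontrivial character $\chi$ by
\[
\tau_\chi(w)=\int_{\R^2/\Z^2}\chi(j_{w'}-j_w).
\]

\begin{lemma}\label{lem:multipliers}
\begin{enumerate}
\item If $w=(\xi,h)$ with $0<h\le1$, then $\tau_\chi(w)=1-h$.
\item If $w=(\xi,1+\epsilon)$ with $0<\epsilon<1/(4g)$ and $0\le\xi\le g\epsilon$, then
\begin{equation}\label{eq:multiplier}
\tau_\chi(w)=-\epsilon+|1-\chi(1)|^2\,\kappa(\xi,\epsilon).
\end{equation}
Here $\kappa$ is continuous and independent of $\chi$. It vanishes at $\xi=0$ and is positive for $0<\xi<g\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
We compute $\int\chi(N_\Delta)$. The answer is real, so the sign in \eqref{eq:triangle} does not matter.

Let $w=(\xi,h)$. The section of $\Delta$ at height $y\in(0,h)$ is the interval $[\xi y/h,(\xi+g)y/h]$, of length $t=gy/h$. Let $m_y$ be the multiplicity with which it covers $\R/\Z$. Then $m_y=\lfloor t\rfloor+1$ on a set of measure $t-\lfloor t\rfloor$, and $m_y=\lfloor t\rfloor$ elsewhere. Hence
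\begin{equation}\label{eq:layers}
\int_0^h\int_0^1\chi(m_y(x))\,dx\,dy=\frac hg\sum_{i=0}^{g-1}\frac{\chi(i)+\chi(i+1)}2=0.
\end{equation}
If $h\le1$, the rest of the torus has area $1-h$ and $N_\Delta=0$ there. This proves (1).

Let $h=1+\epsilon$. At heights $\epsilon<y<1$ we have $N_\Delta=m_y$, and at heights $0<y<\epsilon$ we have $N_\Delta=m_y+m_{y+1}$. Put
\[
E=\Delta\cap\{y\le\epsilon\},\qquad F=(\xi,\epsilon)-E.
\]
Both triangles lie in $[-\frac14,\frac14]\times[0,\epsilon]$. For $0<y<\epsilon$, adjoining the section of $F$ at height $y$ to the left of the section of $\Delta$ at height $y+1$ gives an interval of length $g$. Thus $m_y=\mathbf1_E$ and $m_{y+1}=g-\mathbf1_F$, and so
\[
\chi(m_y+m_{y+1})=\chi(m_y)+\chi(m_{y+1})-1+|1-\chi(1)|^2\,\mathbf1_{E\cap F}.
\]
Integrating and using \eqref{eq:layers} gives \eqref{eq:multiplier} with $\kappa=\area(E\cap F)$. If $\xi=0$, the two triangles lie on opposite sides of the vertical axis. If $0<\xi<g\epsilon$, the center of symmetry $(\xi/2,\epsilon/2)$ is interior to both.
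\end{proof}

Infinite sequences of small twists produce sheet functions.

\begin{proposition}\label{prop:base}
In the chart \eqref{eq:chart} with $0<\gamma<1$, the surfaces that have a sheet function and no horizontal saddle connection form a set of dimension at least $9/2$.
\end{proposition}

\begin{proof}
Choose integers
\[
2^n\le a_n<2^{n+1},\qquad 0\le b_n\le B_n:=\left\lfloor\frac{2^n}{g(n+10)^2}\right\rfloor\qquad(n\ge1).
\]
Put $\alpha=[0;a_1,a_2,\ldots]$ and $\beta=-g\sum_nb_n\theta_n$. For $0<\gamma<1$, consider the slits
\[
w_n=(\gamma,\beta)+g\sum_{i<n}b_iv_i
\]
of $M(\Lambda_\alpha,(\gamma,\beta))$. Since $q_{i+1}\ge2^{i+1}q_i$, we have
\begin{equation}\label{eq:tails}
|(w_n)_x|\ll\frac{q_n}{n^2},\qquad
|(w_n)_y|\le g\sum_{i\ge n}B_i|\theta_i|\le\frac2{(n+10)^2q_n}.
\end{equation}
Thus $|w_n\times v_n|\ll n^{-2}$. By Lemma~\ref{lem:twist} and the Borel--Cantelli lemma, the suitably normalized indices $j_{w_n}$ converge almost everywhere to a function $j$ with $j\circ\sigma=j+1$. The horizontal flow for time $t$ changes $j_{w_n}$ only on a set of area at most $g|t(w_n)_y|$, which tends to zero. Hence $j$ is a sheet function.

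Give each $a_n$ the uniform distribution on its range. We have $\log_2q_n=n^2/2+O(n)$, so a continued fraction cylinder of rank $n$ has mass $2^{-n^2/2+O(n)}$ and length $2^{-n^2+O(n)}$. By the mass distribution principle, the values of $\alpha$ form a set of dimension at least $1/2$.

Fix $\alpha$ and give each $b_n$ the uniform distribution. By \eqref{eq:convergents} and \eqref{eq:tails}, two sequences that first differ at the index $n$ give values of $\beta$ at distance at least $1/(2q_{n+1})$. A fixed initial segment of length $n$ has mass $2^{-n^2/2+O(n\log n)}$. Hence the values of $\beta$ form a set of dimension one. Removing the countable set $\Z+\alpha\Z$ excludes horizontal saddle connections.

By Theorem~\ref{thm:slices}, the remaining pairs $(\alpha,\beta)$ have dimension at least $3/2$. The free parameters $\gamma$ and $p$ add three dimensions.
\end{proof}

\section{Short slits and horocycles on the base torus}\label{sec:short}
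The next lemma is a version of Masur's criterion \cite{Masur} that also records the monodromy.

\begin{lemma}\label{lem:short}
Let $\chi$ have order $d\ge2$, and let $\psi$ be an invariant function on $M=M(\Lambda,z)$ with $|\psi|=1$ and $\psi\circ\sigma=\chi(1)\psi$. Suppose that $q_n\to\infty$ and that the lattices $D_{q_n}\Lambda$ stay in a compact set. Then there are $w_n\in z+d\Lambda$ with $D_{q_n}w_n\to0$.

If $d=g$ and $\psi=\chi(j)$ for a sheet function $j$, then the indices $j_{w_n}$ can be normalized so that $\area\{j\ne j_{w_n}\}\to0$.
\end{lemma}

\begin{proof}
It suffices to prove this along some subsequence of any given subsequence. The function $\psi$ descends to the $d$-fold cover $M/\langle\sigma^d\rangle$, for which every vector of $z+d\Lambda$ is a slit. Pass to a subsequence and choose $w_n\in z+d\Lambda$ so that $D_{q_n}\Lambda\to\Lambda_\infty$ and $D_{q_n}w_n\to w_\infty$.

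Let $\psi_n$ be $\psi$ regarded as a function on $D_{q_n}M$. Time $t$ of the vertical flow on this surface is time $t/q_n$ of the vertical flow on $M$, and that flow acts continuously on $L^1(M)$. The $L^1$ distance between $\psi_n$ and its vertical translates therefore tends to zero, uniformly for bounded $t$.

Consider an embedded closed rectangle in $(\R^2/\Lambda_\infty)\setminus\{0,w_\infty\}$. On each of its lifts, $\psi_n$ depends only on $y$, so it is asymptotic in $L^1$ to a constant of modulus one. After a diagonal extraction these constants converge, and they agree on overlaps. Following them around a loop shows that $\chi$ is trivial on the intersection number of that loop with $[0,w_\infty]$.

A small loop around $0$ now forces $w_\infty\in\Lambda_\infty$. A loop in the class $v\in\Lambda_\infty$ then has intersection number $\pm w_\infty\times v$, so $w_\infty\in d\Lambda_\infty$. Changing $w_n$ by vectors of $d\Lambda$, we may take $w_\infty=0$. The limit of $\psi_n$ is then constant on each sheet. If $\psi=\chi(j)$, these constants are values of $\chi$, which gives the last assertion.
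\end{proof}

To use Lemma~\ref{lem:criterion}, we need limit lattices that are aperiodic. They are supplied by the usual nondivergence argument for horocycles \cite{Dani}.

\begin{lemma}\label{lem:aperiodic}
Let $\Lambda_n$ be unimodular lattices and $I_n$ compact intervals such that
\begin{equation}\label{eq:nondegenerate}
\inf_{v\in\Lambda_n\setminus\{0\}}\ \sup_{r\in I_n}|u_rv|\longrightarrow\infty.
\end{equation}
Along a subsequence, there are $r_n\in I_n$ such that $u_{r_n}\Lambda_n$ converges to an aperiodic lattice.
\end{lemma}

\begin{proof}
For $m\ge1$, put $\epsilon_m=2^{-m}/(16m)$. For a primitive $v\in\Lambda_n$ with $|v_y|\le\epsilon_m$, let
\[
J_v=\{r:|v_x+rv_y|<1/(2\epsilon_m)\},\qquad J_v'=\{r:|v_x+rv_y|\le m\}.
\]
Independent lattice vectors have determinant at least one in absolute value, so the sets $J_v$ for distinct pairs $\pm v$ are disjoint. For fixed $m$ and large $n$, none of them contains $I_n$, by \eqref{eq:nondegenerate}. If $J_v'$ meets $I_n$, it follows that $v_y\ne0$ and
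\[
|J_v\cap I_n|\ge\frac{1/(2\epsilon_m)-m}{|v_y|}\ge\frac{|J_v'|}{8m\epsilon_m}.
\]
The sets $J_v'$ therefore cover a proportion at most $2^{-m-1}$ of $I_n$.

We can thus choose $m_n\to\infty$ and $r_n\in I_n$ such that $u_{r_n}\Lambda_n$ has no nonzero vector in $[-m,m]\times[-\epsilon_m,\epsilon_m]$ for any $m\le m_n$. By Mahler's criterion a subsequence converges, and its limit has no nonzero horizontal vector.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
Write $M=M(\Lambda,z)$. The lattice is aperiodic, so by \eqref{eq:chart} and \eqref{eq:convergents} the orbit $D_q\Lambda$ returns to a compact set along a sequence $q_n\to\infty$. Lemma~\ref{lem:short} gives slits $w_n=(x_n,y_n)$ with
\begin{equation}\label{eq:approximation}
D_{q_n}w_n\to0,\qquad\area\{j\ne j_{w_n}\}\to0.
\end{equation}

The set $z+\Lambda$ is discrete and omits the origin, and $y_n\to0$. Hence $y_n/x_n\to0$. Let $A_n\to I$ be the lower triangular unipotent matrix that makes $w_n$ horizontal. Then $\trem(A_nM,s\circ j_{w_n})\in Z(s)$, and Lemma~\ref{lem:limits} gives
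\begin{equation}\label{eq:membership}
\trem(M,s\circ j)\in Z(s).
\end{equation}
So far we have used only the sheet function and the aperiodicity of $\Lambda$. Since $Z(s)$ is closed and $U$-invariant, it contains the orbit closure.

For the other inclusion, note that $y_n\ne0$ because $M$ has no horizontal saddle connection. Fix $\rho\ne0$ and $0<\delta<|\rho|$, and put
\[
I_n=\{r:|x_n+ry_n-\rho|\le\delta\}.
\]
We check \eqref{eq:nondegenerate} with $\Lambda_n=\Lambda$. Suppose that a nonzero $v\in\Lambda$ has $|u_rv|\le C$ on $I_n$. Since $|I_n|=2\delta/|y_n|$, we get $|v_y|\le C|y_n|/\delta$. Evaluating at a point of $I_n$ then gives $|v_x|\le C'(1+|x_n|)$, with $C'$ independent of $n$. Thus $|D_{q_n}v|\ll|D_{q_n}w_n|+1/q_n$. For large $n$, this contradicts the compactness of the lattices $D_{q_n}\Lambda$.

By Lemma~\ref{lem:aperiodic}, along a subsequence there are $r_n\in I_n$ with
\[
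u_{r_n}\Lambda\to\Lambda_\infty,\qquad u_{r_n}w_n\to(\rho',0),\qquad|\rho'-\rho|\le\delta,
\]
where $\Lambda_\infty$ is aperiodic. Horocycle maps preserve area, so \eqref{eq:commute}, \eqref{eq:approximation} and Lemma~\ref{lem:limits} give
\[
u_{r_n}\trem(M,s\circ j)\longrightarrow S(\Lambda_\infty,\rho',s).
\]
As $\rho$ and $\delta$ are arbitrary, Lemma~\ref{lem:criterion} completes the proof.
\end{proof}

\section{Averaging along a twist}\label{sec:averaging}
We now show that the multipliers of Lemma~\ref{lem:multipliers} act on the functions $s$ without leaving $Z(s)$.

\begin{proposition}\label{prop:averaging}
Let $w$ be as in either part of Lemma~\ref{lem:multipliers}. Define the mean-zero function $s'$ by $\hat s'(\chi)=\tau_\chi(w)\hat s(\chi)$ for $\chi\ne1$. Then $Z(s')\subset Z(s)$.
\end{proposition}

\begin{proof}
The surface $S(\Lambda,\rho,s')$ depends continuously on $s'$, and $Z(s)$ is closed. We may therefore assume that $w$ has irrational slope. Apply an element of $\SL_2(\R)$ that takes $w$ to $(0,1)$ and $w'=w+(g,0)$ to a horizontal vector. Keep the names $w,w'$ for the images, and let $\Lambda_0$ be the image of $\Z^2$. It has no nonzero vertical vector.

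Fix $\rho\ne0$ and $0<\delta<|\rho|$. Put $\Lambda_n=\diag(n,1/n)\Lambda_0$ and $I_n=[n(\rho-\delta),n(\rho+\delta)]$. For $v\in\Lambda_0$,
\begin{equation}\label{eq:stretch}
u_r\diag(n,1/n)v=\left(nv_x+\frac rnv_y,\ \frac{v_y}n\right).
\end{equation}
If this vector is bounded on $I_n$, then $v_y=O(1)$ and $v_x=O(1/n)$, which forces $v=0$ for large $n$. Lemma~\ref{lem:aperiodic} thus gives a subsequence of matrices $A_n=u_{r_n}\diag(n,1/n)$ with
\[
A_n\Lambda_0\to\Lambda_\infty,\qquad A_nw\to(\rho',0),\qquad|\rho'-\rho|\le\delta,
\]
where $\Lambda_\infty$ is aperiodic. The slit $A_nw'$ is horizontal, so
\[
\trem\bigl(A_nM(\Lambda_0,w),\,s\circ j_{w'}\bigr)\in Z(s).
\]

Write $\chi(j_{w'})=f_\chi\cdot\chi(j_w)$, where $f_\chi=\chi(j_{w'}-j_w)$ is a fixed function on $\R^2/\Lambda_0$ with mean $\tau_\chi(w)$. The map $A_n$ takes the Fourier mode $e^{2\pi i\,v\times x}$ to $e^{2\pi i\,A_nv\times x}$. By \eqref{eq:stretch}, $|A_nv|\to\infty$ for every nonzero $v\in\Lambda_0$. Hence $f_\chi\circ A_n^{-1}$ converges weak-$*$ to the constant $\tau_\chi(w)$. Meanwhile the index of the slit $A_nw$ converges in measure to the index $j_\infty$ of $(\rho',0)$.

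It follows that the functions $s\circ j_{w'}$ converge weak-$*$ to $s'\circ j_\infty$. By Lemma~\ref{lem:limits}, $S(\Lambda_\infty,\rho',s')\in Z(s)$. Now apply Lemma~\ref{lem:criterion}.
\end{proof}

Let $k=k(s)\ge1$, and choose representatives $\chi_1,\ldots,\chi_k$ of the pairs on which $\hat s$ is nonzero. For $\tau\in\R^k$, let $s_\tau$ be obtained from $s$ by multiplying $\hat s(\chi_i)$ and $\hat s(\bar\chi_i)$ by $\tau_i$.

\begin{corollary}\label{cor:open}
There is a nonempty open set $O\subset\R^k$ such that $Z(s_\tau)\subset Z(s)$ for all $\tau\in O$.
\end{corollary}

\begin{proof}
The numbers $t_i=|1-\chi_i(1)|^2$ are distinct. By Lemma~\ref{lem:multipliers}(2) and the intermediate value theorem, the pairs $(\epsilon,\kappa)$ that occur in \eqref{eq:multiplier} include a nonempty open subset of $(0,\infty)^2$. Applying Proposition~\ref{prop:averaging} $k$ times gives $Z(s_\tau)\subset Z(s)$ whenever
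\[
\tau_i=Q(t_i),\qquad Q(t)=\prod_{l=1}^k(\kappa_lt-\epsilon_l),
\]
with all $(\epsilon_l,\kappa_l)$ in this open set. Choose the factors to have distinct roots. Every real polynomial of degree $k$ close to $Q$ is then a product of nearby factors. Evaluation at $t_1,\ldots,t_k$ is a surjective linear map to $\R^k$, so it is open.
\end{proof}

\section{Integer histories and period fibers}\label{sec:fibers}
Fix a chart \eqref{eq:chart} and a continuous choice of reflection $\iota$ over it. For a nontrivial character $\chi$, put
\[
H_\chi=\{c\in H^1(M,\Sigma;\C):\sigma^*c=\chi(1)c\},\qquad
V_\chi=\{c\in H_\chi:\iota^*c=-\bar c\}.
\]
Since $\iota^*dy=-dy$, the conditions \eqref{eq:psi} imply that $c_\chi:=[\psi_\chi\,dy]$ belongs to $V_\chi$. The map $\sigma$ fixes both zeros, so $H_\chi$ is identified with the corresponding eigenspace in absolute cohomology. Write
\[
\langle c,c'\rangle=\int_Mc\wedge\overline{c'}.
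\]

\begin{lemma}\label{lem:real-form}
The space $V_\chi$ has real dimension two, $H_\chi=V_\chi\oplus iV_\chi$, and $\langle\cdot,\cdot\rangle$ restricts to a nonzero real area form on $V_\chi$.

Let $\chi$ have order $d$, and let $w\in z+d\Lambda$ be an embedded slit of $M/\langle\sigma^d\rangle$. Suppose that $A,B$ are closed curves in one sheet of this cover that miss the slit and form a symplectic basis of its torus. Then
\begin{equation}\label{eq:bilinear}
\langle c,c'\rangle=g\bigl(c(A)\overline{c'(B)}-c(B)\overline{c'(A)}\bigr)\qquad(c,c'\in H_\chi).
\end{equation}
\end{lemma}

\begin{proof}
The classes in $H_\chi$ are pulled back from $M/\langle\sigma^d\rangle$. The $d$ translates of $(A,B)$ form a symplectic basis for the homology of this surface. A class in $H_\chi$ is therefore freely determined by $(c(A),c(B))$, and the bilinear relations give \eqref{eq:bilinear}. Embedded slits exist at generic parameters in the chart. Thus $H_\chi$ has complex dimension two, and the pairing is nondegenerate on it.

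The relation $\iota\sigma=\sigma^{-1}\iota$ shows that $c\mapsto-\overline{\iota^*c}$ is an antilinear involution of $H_\chi$. Its fixed space is $V_\chi$. Since $\iota$ preserves orientation, for $c,c'\in V_\chi$ we have
\[
\langle c,c'\rangle=\int_M\iota^*c\wedge\iota^*\overline{c'}=\overline{\langle c,c'\rangle}.
\]
The pairing is skew-Hermitian, so its restriction to $V_\chi$ is real and alternating. It is nondegenerate because $V_\chi$ spans $H_\chi$ over $\C$.
\end{proof}

For the next two lemmas take $p=I$, and restrict $(\alpha,\beta,\gamma)$ to a compact box $\mathcal K$ in the chart. A vector of $z+\Lambda_\alpha$ has the form $(\gamma+m,\ \beta+m\alpha-l)$, and we call $(m,l)\in\Z^2$ its \emph{label}.

Suppose that $\alpha$ is irrational and that some $\psi_\chi$ in \eqref{eq:psi} is nonzero. Its modulus is constant, by ergodicity on the base. Fix $0<\epsilon\le1/10$. By Lemma~\ref{lem:short}, for all $n$ from some index $n_0\ge1$ on, there is $w_n\in z+\Lambda_\alpha$ with
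\begin{equation}\label{eq:short}
|(w_n)_x|\le\epsilon q_n,\qquad|(w_n)_y|\le\epsilon/q_n.
\end{equation}
This vector is unique, since the difference of two such vectors has determinant less than one with both $v_{n-1}$ and $v_n$. After increasing $n_0$, we may therefore assume that
\begin{equation}\label{eq:separating}
w_n\in z+d\Lambda_\alpha\quad\text{whenever $\psi_\chi\ne0$ and $\chi$ has order $d$.}
\end{equation}

The difference $w_{n+1}-w_n$ is a lattice vector. By \eqref{eq:convergents} and \eqref{eq:short}, its determinant with $v_n$ is at most $4\epsilon<1$ in absolute value. Consequently,
\begin{equation}\label{eq:digits}
w_{n+1}=w_n+b_nv_n,\qquad b_n\in\Z,\qquad|b_n|\le2\epsilon\frac{q_{n+1}}{q_n}\le4\epsilon a_{n+1}.
\end{equation}
Call $n_0$, the partial quotients $a_1,\ldots,a_{n_0}$ and the label of $w_{n_0}$ the \emph{root}. There are countably many roots. A \emph{history} of depth $n\ge n_0$ is a root followed by pairs $(a_{i+1},b_i)$, $n_0\le i<n$, with $|b_i|\le4\epsilon a_{i+1}$. It determines $q_n$ and the label of $w_n$.

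\begin{lemma}\label{lem:histories}
For every $t>2$, there is $0<\epsilon\le1/10$ such that, for each root, the sum of $q_n^{-t}$ over its histories of all depths is finite.
\end{lemma}

\begin{proof}
For a finite word $W$ of positive integers, let $q(W)$ be the denominator of its continued fraction, with $q(\emptyset)=1$. Then $q(WW')\ge q(W)q(W')$. At most $2q$ nonempty words have denominator $q$, so
\[
C_t:=\sum_Wq(W)^{-t}<\infty.
\]
Cut the word $(a_{n_0+1},\ldots,a_n)$ at the letters $a_{i+1}$ for which $b_i\ne0$. Such a letter $a$ allows at most $8\epsilon a$ values of $b_i$. If there are $l$ such letters, there are $l+1$ remaining words, possibly empty. The sum in the statement is therefore at most
\[
\sum_{l\ge0}C_t^{\,l+1}\Bigl(8\epsilon\sum_{a\ge1}a^{1-t}\Bigr)^l,
\]
which is finite for small $\epsilon$.
\end{proof}

\begin{lemma}\label{lem:fiber}
Fix a history of depth $n$ and put $q=q_n$. The tuples
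\[
(\alpha,\beta,\gamma,c_{\chi_1},\ldots,c_{\chi_k})\in\mathcal K\times V_{\chi_1}\times\cdots\times V_{\chi_k}
\]
that arise from functions satisfying \eqref{eq:psi} and \eqref{eq:separating} with this history can be covered by $O(q^{3+2k})$ balls of radius $q^{-2}$. The implied constant does not depend on the history.
\end{lemma}

\begin{proof}
Let $\mathcal B\subset\mathcal K$ be the set where $\alpha$ lies in the closed cylinder of $a_1,\ldots,a_n$ and the vector with the label $(m,l)$ of $w_n$ satisfies \eqref{eq:short}. These conditions are convex. The cylinder has length at most $q^{-2}$, and $m=O(q)$ if $\mathcal B$ is nonempty. Hence $\beta$ ranges over an interval of length $O(q^{-1})$, while $\gamma$ is bounded. So $\mathcal B$ is covered by $O(q^3)$ balls of radius $q^{-2}$.

It remains to cover the possible values of each $c_\chi$ by $O(q^2)$ balls. Let $\chi$ have order $d$. If $(m,l)\notin d\Z^2$, then $c_\chi=0$ by \eqref{eq:separating}. Otherwise $w_n$ is a slit of $M/\langle\sigma^d\rangle$ throughout $\mathcal B$.

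In the basis $(v_{n-1},v_n)$, both coordinates of $w_n$ have absolute value at most $2\epsilon<1/2$. The closed geodesics in the directions $v_{n-1}$ and $v_n$ through the point $(v_{n-1}+v_n)/2$ therefore miss the slit. Lift them to closed curves $A,B$ in one sheet. They vary continuously over the convex set $\mathcal B$, so their homology classes are constant. Each has total vertical variation at most $1/q$. Since $|\psi_\chi|\le1$, we get
\[
|c_\chi(A)|\le1/q,\qquad|c_\chi(B)|\le1/q.
\]
By \eqref{eq:bilinear}, any two of the possible classes, even at different points of $\mathcal B$, satisfy
\begin{equation}\label{eq:pairing}
|\langle c,c'\rangle|\le2g\,q^{-2}.
\end{equation}

Fix a Euclidean norm on $V_\chi$, and let $L$ be the supremum of the norms of these classes. Then $L=O(1)$, because $\mathcal K$ is compact and $|\psi_\chi|\le1$. If $L\le1/q$, the classes lie in a disc of radius $1/q$. If $L>1/q$, choose a class $c$ of norm at least $L/2$. By Lemma~\ref{lem:real-form} and \eqref{eq:pairing}, all the classes lie in a rectangle of length $2L$ along $c$ and width $O(q^{-2}/L)$. In either case, $O(q^2)$ balls of radius $q^{-2}$ suffice.
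\end{proof}

\begin{proposition}\label{prop:upper}
If $k=k(s)\ge1$, then $\dim_HZ(s)\le9/2+k$.
\end{proposition}

\begin{proof}
Represent the points of $Z(s)$ as in Lemma~\ref{lem:structure}. By \eqref{eq:path}, their periods are $[\omega]+\sum_\chi\hat s(\chi)c_\chi$, with $c_{\bar\chi}=\overline{c_\chi}$. In a chart, this is a smooth function of $M$ and $c_{\chi_1},\ldots,c_{\chi_k}$. We distinguish three cases.

If all the $\psi_{\chi_i}$ vanish, the point lies in $\mathcal E_g$, which has dimension $5$.

Suppose next that $\Lambda$ has a horizontal vector. Such surfaces form countably many four-dimensional families. The base torus consists of one or two horizontal cylinders. If there are two, the monodromies of their cores differ by $\pm1$. Thus a nontrivial $\chi$ is trivial on the monodromy of at most one core. Flowing once around a cylinder acts by its monodromy, so $\psi_\chi$ vanishes over every other cylinder. It follows that $c_\chi$ is a complex multiple of the class dual to a $\chi$-weighted sum of lifted cores. There are countably many such complex lines, and each meets $V_\chi$ in at most a real line. These points form a set of dimension at most $4+k$.

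In the remaining case, $\Lambda$ is aperiodic and some $\psi_{\chi_i}$ is nonzero. Fix $D>5/2+k$, put $t=2D-3-2k>2$, and choose $\epsilon$ from Lemma~\ref{lem:histories}. There are countably many choices of chart, reflection, compact box and root, so we may fix them. For $p=I$, Lemma~\ref{lem:fiber} gives at every depth $n$ a cover for which the sum of the $D$th powers of the radii is at most
\[
C\sum_{\text{histories of depth }n}q_n^{3+2k-2D}=C\sum_{\text{histories of depth }n}q_n^{-t}.
\]
This tends to zero by Lemma~\ref{lem:histories}, and the radii tend to zero uniformly. The tuples with $p=I$ thus have dimension at most $5/2+k$. The general point is a smooth function of such a tuple and of $p\in P$, which adds at most two dimensions.
\end{proof}

\section{From splittings to the dimension of the orbit closure}\label{sec:dimension}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:closure}, the orbit closure is $Z(s)$. Proposition~\ref{prop:upper} gives the upper bound in \eqref{eq:main}.

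For the lower bound, let $\mathcal N$ be the set of surfaces in Proposition~\ref{prop:base}, and choose a sheet function $j$ on each $M'\in\mathcal N$. Let $O$ be the open set of Corollary~\ref{cor:open}. By \eqref{eq:membership},
\[
\trem(M',s_\tau\circ j)\in Z(s_\tau)\subset Z(s)\qquad(M'\in\mathcal N,\ \tau\in O).
\]
Let $E$ be the set of periods of these tremors. Each $s_\tau$ has mean zero, so averaging over the powers of $\sigma$ is a linear map that sends $E$ onto the set of periods of $\mathcal N$. That set has dimension at least $9/2$.

The fiber over $M'$ is a translate of the image of $O$ under the linear map $\tau\mapsto[(s_\tau\circ j)\,dy]$. This map is injective. Indeed, if $[\phi\,dy]=0$, then $\phi\,dy$ has a continuous primitive that is constant on horizontal leaves. The horizontal flow on $M'$ is minimal, since there is no horizontal saddle connection. The primitive is therefore constant, and $\phi=0$.

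Every fiber thus has dimension $k(s)$, and Theorem~\ref{thm:slices} gives
\[
\dim_HZ(s)\ge\dim_HE\ge\frac92+k(s).
\]
The surfaces $M$ exist by Proposition~\ref{prop:base}. Finally, $G$ has $\lfloor g/2\rfloor$ pairs of nontrivial characters, so $k(s)$ takes every value from $1$ to $\lfloor g/2\rfloor$.
\end{proof}

In genus two, we can list all the points of the orbit closure.

\begin{corollary}\label{cor:genus-two}
Let $g=2$, $a>0$, and $s_a=(a,-a)$. Then
\begin{equation}\label{eq:genus-two}
Z(s_a)=\{\trem(M,\phi):M\in\mathcal E_2,\ \phi\text{ real and invariant},\ \phi\circ\sigma=-\phi,\ |\phi|\le a\}.
\end{equation}
This set is the orbit closure of Chaika--Smillie--Weiss, and its Hausdorff dimension is $11/2$. The horocycle orbit of $\trem(M,\phi)$ is dense in it whenever $M$ has no horizontal saddle connection and $|\phi|=a$.
\end{corollary}

\begin{proof}
Lemma~\ref{lem:structure} shows that $Z(s_a)$ is contained in the right side of \eqref{eq:genus-two}. By Lemma~\ref{lem:multipliers}(1) and Proposition~\ref{prop:averaging}, we have $Z(s_b)\subset Z(s_a)$ for $0\le b\le a$. It therefore suffices to place each $\trem(M,\phi)$ on the right side in one of these sets. Write $M=M(\Lambda,z)$.

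If $\phi=0$, choose slits whose slopes tend to zero, and make them horizontal by matrices tending to $I$. This shows that $M\in Z(s_0)$. If $\phi\ne0$ and $\Lambda$ is aperiodic, then $|\phi|$ is a constant $b>0$. Hence $\phi=s_b\circ j$ for a sheet function $j$, and \eqref{eq:membership} applies.

Suppose that $\phi\ne0$ and that $\Lambda$ has a primitive horizontal vector $v$. Choose a slit $w$ with $|w\times v|\le1$. A horizontal cylinder crossed by $w$ has nontrivial monodromy, so $\phi$ vanishes over it. Let $C$ be the cylinder that is not crossed. Replacing $\phi$ by its averages $\pm b$ on the two lifts of $C$ does not change the tremor. Normalize $j_w$ so that $\phi=s_b\circ j_w$ over $C$, with $0\le b\le a$.

If $w$ is horizontal, the tremor now lies in $Z(s_b)$ by definition. Otherwise put $w_n=w+2nv$. Over $C$, we have $j_{w_n}=j_w$ by Lemma~\ref{lem:twist}. Over the other cylinder, $s_b\circ j_{w_n}$ changes sign along vertical segments at equally spaced heights, and the spacing tends to zero. Thus $s_b\circ j_{w_n}\to\phi$ weak-$*$. Making $w_n$ horizontal by matrices tending to $I$ and applying Lemma~\ref{lem:limits}, we obtain $\trem(M,\phi)\in Z(s_b)$. This proves \eqref{eq:genus-two}.

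The tremors with $\Lambda$ aperiodic include a dense subset of the surfaces $S(\Lambda,\rho,s_a)$. Their closure, which is the set considered in \cite{CSW}, is therefore $Z(s_a)$. The remaining assertions follow from Theorems~\ref{thm:main} and~\ref{thm:closure}, since $k(s_a)=1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BSW} M.~Bainbridge, J.~Smillie and B.~Weiss, \emph{Horocycle dynamics: new invariants and eigenform loci in the stratum $\mathcal H(1,1)$}, Mem. Amer. Math. Soc. \textbf{280} (2022), no.~1384.

\bibitem{CSW} J.~Chaika, J.~Smillie and B.~Weiss, \emph{Tremors and horocycle dynamics on the moduli space of translation surfaces}, arXiv:2004.04027.

\bibitem{Cheung} Y.~Cheung, \emph{Hausdorff dimension of the set of nonergodic directions}, Ann. of Math. (2) \textbf{158} (2003), 661--678.

\bibitem{CHM} Y.~Cheung, P.~Hubert and H.~Masur, \emph{Dichotomy for the Hausdorff dimension of the set of nonergodic directions}, Invent. Math. \textbf{183} (2011), 337--383.

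\bibitem{Dani} S.~G.~Dani, \emph{On orbits of unipotent flows on homogeneous spaces}, Ergodic Theory Dynam. Systems \textbf{4} (1984), 25--34.

\bibitem{EMaMo} A.~Eskin, J.~Marklof and D.~Witte Morris, \emph{Unipotent flows on the space of branched covers of Veech surfaces}, Ergodic Theory Dynam. Systems \textbf{26} (2006), 129--162.

\bibitem{EMZ} A.~Eskin, H.~Masur and A.~Zorich, \emph{Moduli spaces of Abelian differentials: the principal boundary, counting problems, and the Siegel--Veech constants}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{97} (2003), 61--179.

\bibitem{EMM} A.~Eskin, M.~Mirzakhani and A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\SL(2,\R)$ action on moduli space}, Ann. of Math. (2) \textbf{182} (2015), 673--721.

\bibitem{Federer} H.~Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{GP} M.~Guenais and F.~Parreau, \emph{Valeurs propres de transformations li\'ees aux rotations irrationnelles par des fonctions en escalier}, preprint, 2006.

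\bibitem{Hedlund} G.~A.~Hedlund, \emph{Fuchsian groups and transitive horocycles}, Duke Math. J. \textbf{2} (1936), 530--542.

\bibitem{KZ} M.~Kontsevich and A.~Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. \textbf{153} (2003), 631--678.

\bibitem{Masur} H.~Masur, \emph{Hausdorff dimension of the set of nonergodic foliations of a quadratic differential}, Duke Math. J. \textbf{66} (1992), 387--442.

\bibitem{MS} H.~Masur and J.~Smillie, \emph{Hausdorff dimension of sets of nonergodic measured foliations}, Ann. of Math. (2) \textbf{134} (1991), 455--543.

\bibitem{SW} J.~Smillie and B.~Weiss, \emph{Minimal sets for flows on moduli space}, Israel J. Math. \textbf{142} (2004), 249--260.

\bibitem{Veech} W.~A.~Veech, \emph{Strict ergodicity in zero dimensional dynamical systems and the Kronecker--Weyl theorem mod $2$}, Trans. Amer. Math. Soc. \textbf{140} (1969), 1--33.

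\bibitem{Wei} Y.~Wei, \emph{Hausdorff dimension of nonergodic directions in higher genus via effective equidistribution}, arXiv:2611.07833.
\end{thebibliography}

\end{document}
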